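\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{microtype}

\hypersetup{hidelinks}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}

\title[The Mesh Problem for $\Lambda(p)$ Sets]{The Mesh Problem for $\Lambda(p)$ Sets in Abelian Groups of Unbounded Torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1960, Rudin proved that $\Lambda(p)$ sets are sparse in arithmetic progressions. More generally, a set that is $\Lambda(p)$ for every $p$ meets each generalized progression of volume $V$, whatever its rank, in $V^{o(1)}$ points. We prove that the converse fails at every exponent. For each $p>0$, every abelian group of unbounded torsion, and in particular $\Z$, contains a set that satisfies this condition and is not a $\Lambda(p)$ set. The proof produces arbitrarily large sets $A$ with $|A+A|\leq|A|^{1+\varepsilon}$ that meet every progression of volume $|A|^{O(1)}$ in only $|A|^{o(1)}$ points. Combined with a theorem of Gowers, Green, Manners and Tao, this shows that a polynomial Freiman theorem with progressions of unrestricted rank holds in a group exactly when the group has bounded torsion.
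\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Throughout, $\Gamma$ is a discrete abelian group, viewed as the group of characters of a compact abelian group $G$. For $0<p<\infty$, a subset $\Lambda\subseteq\Gamma$ is a \emph{$\Lambda(p)$ set} if
$$
        \|f\|_{L^p(G)}\leq C\|f\|_{L^{p/2}(G)}
$$
for some constant $C$ and all trigonometric polynomials $f$ with frequencies in $\Lambda$. By H\"older's inequality, all the $L^q$ norms with $0<q\leq p$ are then equivalent on such polynomials. In particular, the condition gets stronger as $p$ grows. Sidon sets are $\Lambda(p)$ sets for every $p$; see \cite{Rudin,LR} for the basic theory.

Sidon sets admit an arithmetic description. Pisier \cite{Pisier} proved that $\Lambda\subseteq\Gamma\setminus\{0\}$ is Sidon exactly when each finite $A\subseteq\Lambda$ has a subset of size at least $\delta|A|$ that is \emph{quasi-independent}, meaning that its subset sums are distinct. When $\Gamma$ has \emph{bounded torsion}, that is, $N\Gamma=0$ for some $N\geq1$, Lewko \cite{Lewko} recently proved that these are just the finite unions of quasi-independent sets. This completed a line of work begun in \cite{MM}. No comparable description of $\Lambda(p)$ sets is known. Lewko and Lewko \cite{LL} ruled out one candidate, by constructing a $\Lambda(4)$ set whose finite subsets need not contain proportional $B_2[g]$ sets.

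The other natural candidate is a \emph{mesh condition}, which limits the intersections of $\Lambda$ with progressions. By a \emph{progression} we mean a set
$$
        P=\{a+x_1v_1+\cdots+x_sv_s:\ x_j\in\Z,\ 0\leq x_j<\ell_j\},
$$
where the $\ell_j\geq2$ are integers. Its \emph{rank} is $s$ and its \emph{volume} is $\vol P=\ell_1\cdots\ell_s$. It is \emph{proper} if $|P|=\vol P$. We do not assume that progressions are proper, and we place no restriction on their rank. Rudin \cite{Rudin} bounded the size of a $\Lambda(p)$ set in a progression of rank one, and his method gives the following statement. We recall the short proof at the end of the paper.

\begin{theorem}[Rudin's mesh condition]\label{thm:rudin}
If $p>2$ and $\Lambda$ is a $\Lambda(p)$ set, then there is a constant $C$ such that every progression $P$ satisfies
$$
        |\Lambda\cap P|\leq C(\vol P)^{3(2+\log_2p)/p}.
$$
\end{theorem}

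Hence a set that is $\Lambda(p)$ for all $p$ satisfies
\begin{equation}\label{eq:mesh}
        |\Lambda\cap P|\leq C_\varepsilon(\vol P)^{\varepsilon}
        \qquad\text{for every $\varepsilon>0$ and every progression $P$.}
\end{equation}
Exhibiting a dense progression is the standard way to show that a set is not $\Lambda(q)$. For example, this is how one sees that Bourgain's $\Lambda(p)$ sets \cite{Bourgain} are not $\Lambda(q)$ for $q>p$. Fournier and Pigno \cite{FP} showed that $\Lambda(1)$ sets do not contain parallelepipeds of arbitrarily large dimension, and Hare \cite{Hare} extended this to all $p>0$. A parallelepiped is a proper progression with every $\ell_j=2$, so \eqref{eq:mesh} excludes this obstruction as well.

A strong enough mesh condition is also sufficient. A finite set $A$ lies in a progression of volume $3^{|Q|}$, where $Q$ is any maximal quasi-independent subset of $A$. By Pisier's theorem, the bound $|\Lambda\cap P|\leq C\log(2\vol P)$ therefore forces $\Lambda\setminus\{0\}$ to be Sidon. See Kahane \cite{Kahane} for more on meshes and Sidon sets.

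This raises the problem of whether \eqref{eq:mesh} characterizes the sets that are $\Lambda(p)$ for all $p$, or at least implies the $\Lambda(1)$ property. Our main result is that it does neither, in any group that does not have bounded torsion.

\begin{theorem}\label{thm:main}
Suppose that $\Gamma$ does not have bounded torsion, and let $p>0$. There are a set $\Lambda\subset\Gamma$ that is not a $\Lambda(p)$ set and a constant $C$ such that
\begin{equation}\label{eq:main}
        |\Lambda\cap P|\leq V^{C\log\log\log V/\log\log V}
\end{equation}
for every $V\geq100$ and every progression $P\subseteq\Gamma$ of volume at most $V$.
\end{theorem}

The set $\Lambda$ fails to be $\Lambda(p)$ because it contains sets of very small doubling. The point is that such sets can avoid all progressions.

\begin{theorem}\label{thm:doubling}
Suppose that $\Gamma$ does not have bounded torsion, and let $\varepsilon>0$. There are arbitrarily large finite sets $A\subset\Gamma$ with $|A+A|\leq|A|^{1+\varepsilon}$ that satisfy \eqref{eq:main} in place of $\Lambda$, with $C$ depending only on $\varepsilon$.
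\end{theorem}

In bounded torsion, Gowers, Green, Manners and Tao \cite{GGMT} proved the polynomial Freiman--Ruzsa conjecture. Theorem~\ref{thm:doubling} shows that even a very weak form of their conclusion holds in no other group.

\begin{corollary}\label{cor:freiman}
The group $\Gamma$ has bounded torsion if and only if there is a constant $C$ with the following property. For every finite nonempty $A\subseteq\Gamma$ with $|A+A|\leq K|A|$, some progression $P$ satisfies
$$
        \vol P\leq(2K|A|)^C
        \qquad\text{and}\qquad
        |A\cap P|\geq(2K)^{-C}|A|.
$$
\end{corollary}

The closest earlier work is that of Lovett and Regev \cite{LovettRegev}, who answered a question of Green. For every $c$, they found a set $A$ of doubling $K$ in Euclidean space such that no progression of rank at most $c\log K$ and size at most $|A|$ contains a $K^{-c}$ proportion of $A$. We take from their paper both the example, a ball in a random lattice, and the idea of studying it with the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RSD}. For Theorem~\ref{thm:main} we must allow progressions of every rank, and of every volume from a constant to beyond any fixed power of $|A|$. We must also bound the intersection by $V^{o(1)}$ rather than by a small proportion of $A$. The estimate that does this is the following.

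\begin{theorem}\label{thm:reduced}
For every sufficiently large $n$ there is a lattice $L_n\subset\R^n$ whose balls
$$
        B_n(R)=\{x\in L_n:|x|\leq R\sqrt n\},\qquad R\geq1,
$$
have the following properties.
\begin{enumerate}
\item[(a)] $R^n\leq|B_n(R)|\leq(21R)^n$.
\item[(b)] For every $d\geq6000$ and every affine map $\phi:\R^d\to\R^n$,
$$
        \bigl|B_n(R)\cap\phi(\{0,1\}^d)\bigr|
        \leq\exp\left(C_R\,\frac{d\log\log d}{\log d}\right),
$$
where $C_R$ depends only on $R$.
\end{enumerate}
\end{theorem}

For our lattices, the exponent in (b) is optimal up to the factor $\log\log d$; see the end of Section~\ref{sec:reduced}.

Our arguments do not bear on the decomposition problem for Sidon sets in $\Z$. They also leave open whether \eqref{eq:mesh} implies the $\Lambda(p)$ property in bounded torsion, and whether it does so in $\Z$ once progressions are replaced by sets of lattice points in convex bodies.

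\subsection{Overview of proof}
Every progression of volume $V$ lies in an affine image of $\{0,1\}^d$ with $d\leq2\log_2V$. Suppose that such an image contains many points of a ball in a lattice $L\subset\R^n$. The generators of the image are arbitrary real vectors, and there may be many more than $n$ of them, so we do not try to enumerate them. We work instead with the graph of $\phi$. The pairs
$$
        (z,\lambda\phi(z)),\qquad z\in\{0,1\}^d,\quad\phi(z)\in B_n(R),
$$
lie in $\Z^d\oplus\lambda L$, and for a suitable scale $\lambda$ they have length $O_R(\sqrt d)$.

The reverse Minkowski theorem places these pairs in few cosets of a sublattice $M$ of the graph, with $\det M\leq(\log d)^{2d}$. Let $r$ be the rank of the projection of $M$ to $\lambda L$. Setting some coordinates of $\Z^d$ equal to zero and discarding others turns $M$ into a sublattice of $\Z^r\oplus\lambda L$ that projects injectively to both factors. Neither operation increases the determinant.

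For a random $L$, a first moment computation shows that every such sublattice has determinant at least $d^{cr}$, as long as $d\leq n^2$. Comparing the two bounds gives $r=O(d\log\log d/\log d)$. Since an affine subspace of dimension $r$ contains at most $(21R)^r$ points of the ball, Theorem~\ref{thm:reduced} follows. We then map the balls into $\Gamma$ one after another, without creating any new short relations.

\section{Notation}

Logarithms are natural unless a base is shown. For a finite set $A\subset\Gamma$, let $mA$ be the $m$-fold sumset and let $D_A=\sum_{\gamma\in A}\gamma$, a trigonometric polynomial on $G$. We abbreviate
$$
        \Psi(d)=\frac{d\log\log d}{\log d},\qquad k_0=6000.
$$

A \emph{$d$-cube} in an abelian group is a set $\{a+z_1w_1+\cdots+z_dw_d:z\in\{0,1\}^d\}$. The $w_j$ are arbitrary and may be zero. Writing each $x_j$ in binary shows that a progression of volume $V$ lies in a $d$-cube for every integer $d\geq2\log_2V$, because $\lceil\log_2\ell\rceil\leq2\log_2\ell$ for $\ell\geq2$.

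A \emph{lattice} is a discrete subgroup of a Euclidean space, not necessarily of full rank. Its determinant is its covolume in its real span, with $\det\{0\}=1$. We use two standard facts. First, suppose that $M$ is a lattice, $W$ is a subspace spanned by elements of $M$, and $\pi$ is the orthogonal projection onto $W^\perp$. Then $\pi(M)$ is a lattice and
\begin{equation}\label{eq:det}
        \det M=\det(M\cap W)\,\det\pi(M).
\end{equation}
Second, a linear map of norm at most $1$ that is injective on the span of $M$ does not increase the determinant of $M$.

\section{Random lattices and determinants}\label{sec:random}

Let $L\subset\R^n$ be a lattice and let $\lambda>0$. A \emph{graph lattice of rank $r$ over $\lambda L$} is a lattice in $\R^r\oplus\R^n$ with a basis
$$
        (h_1,\lambda x_1),\ \ldots,\ (h_r,\lambda x_r),
$$
where $h_1,\ldots,h_r\in\Z^r$ are linearly independent and $x_1,\ldots,x_r\in L$ are linearly independent. In this section we show that graph lattices over a random lattice have large determinant. We use the following mean value formula \cite{Siegel,Rogers}.

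\begin{theorem}[Siegel, Rogers]\label{thm:siegel}
Let $L$ be drawn from the invariant probability measure on full-rank lattices of determinant $1$ in $\R^n$. If $1\leq r\leq n-1$ and $F\geq0$ is a Borel function on $(\R^n)^r$, then
$$
        \E\sum_{\substack{x_1,\ldots,x_r\in L\\ \text{linearly independent}}}F(x_1,\ldots,x_r)
        =\int_{(\R^n)^r}F.
$$
\end{theorem}

The gain in our count comes from the next estimate.

\begin{lemma}\label{lem:integral}
If $n$ is sufficiently large, then for every $r\geq1$,
$$
        \int_{\R^{n\times r}}\det(I_r+Y^\top Y)^{-(n+r)/2}\,dY\leq(18/n)^{nr/2}.
$$
\end{lemma}

\begin{proof}
Call the integral $J_r$, and put $J_0=1$. Let $y$ be the last column of $Y$, let $Y'$ consist of the other columns, and set $T=I_n+Y'Y'^\top$. Then
$$
        \det(I_r+Y^\top Y)=\det(T+yy^\top)=\bigl(1+|T^{-1/2}y|^2\bigr)\det T.
$$
We integrate first in $y$, substituting $y=T^{1/2}w$. This leaves the factor $(\det T)^{-(n+r-1)/2}$, so
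$$
        J_r=J_{r-1}\int_{\R^n}\frac{dw}{(1+|w|^2)^{(n+r)/2}}
        \leq J_{r-1}\int_{\R^n}\frac{dw}{(1+|w|^2)^{(n+1)/2}}.
$$
The last integral is half the surface area of the unit sphere in $\R^{n+1}$. By Stirling's formula it is $O((2\pi e/n)^{n/2})$. Since $2\pi e<18$, the lemma follows by induction on $r$.
\end{proof}

\begin{proposition}\label{prop:generic}
For every sufficiently large $n$ there is a full-rank lattice $L\subset\R^n$ of determinant $1$ with the following properties.
\begin{enumerate}
\item[(i)] Every nonzero $x\in L$ has $|x|>\sqrt n/10$.
\item[(ii)] For all integers $k_0\leq k\leq n$ and $1\leq r\leq n-1$, every graph lattice of rank $r$ over $\sqrt{k/n}\,L$ has determinant greater than $k^{r/8}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $L$ at random as in Theorem~\ref{thm:siegel}. The expected number of vectors violating (i) is the Lebesgue measure of a ball of radius $\sqrt n/10$. This is at most $(2\pi e/100)^{n/2}$, which tends to zero.

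For (ii), fix $k$ and $r$, and write $\lambda=\sqrt{k/n}$ and $D=k^{r/8}$. The first projection of a graph lattice is a subgroup $\Delta\leq\Z^r$ of some finite index $q$. For each such $\Delta$, fix an $r\times r$ matrix $H$ whose columns form a basis of $\Delta$. A graph lattice $M$ with first projection $\Delta$ is generated by the columns of
$$
        \begin{pmatrix}H\\ \lambda X\end{pmatrix},
$$
where $X$ is an $n\times r$ matrix whose columns are linearly independent elements of $L$. With $Y=\lambda XH^{-1}$, we have
$$
        \det M=\det(H^\top H+\lambda^2X^\top X)^{1/2}=q\det(I_r+Y^\top Y)^{1/2}.
$$
In particular, $\det M\leq D$ forces $q\leq D$.

Now $dX=q^n\lambda^{-nr}\,dY$, and the indicator of the event $\det M\leq D$ is at most $(D/\det M)^{n+r}$. By Theorem~\ref{thm:siegel} and Lemma~\ref{lem:integral}, the expected number of graph lattices with first projection $\Delta$ and determinant at most $D$ is therefore at most
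$$
        q^n\lambda^{-nr}\left(\frac Dq\right)^{n+r}\left(\frac{18}{n}\right)^{nr/2}
        =q^{-r}D^{n+r}\left(\frac{18}{k}\right)^{nr/2}.
$$

Let $N_r(q)$ be the number of subgroups of index $q$ in $\Z^r$. The Hermite normal form gives $N_1(q)=1$ and $N_r(q)=\sum_{b\mid q}b^{r-1}N_{r-1}(q/b)$. By induction, $N_r(q)\leq q^r$. We sum over all $\Delta$ of index at most $D$ and use $n+r+1\leq2n$. The expected number of graph lattices violating (ii) for this pair $(k,r)$ is then at most
$$
        D^{2n}\left(\frac{18}{k}\right)^{nr/2}=\left(\frac{324}{k}\right)^{nr/4}\leq2^{-nr}.
$$
The sum of these bounds over $k$ and $r$ is at most $n2^{1-n}$. Thus (i) and (ii) both hold with probability tending to one.
\end{proof}

For each large $n\geq k_0$, fix a lattice $L_n$ given by Proposition~\ref{prop:generic}, and define $B_n(R)$ as in Theorem~\ref{thm:reduced}.

\begin{lemma}\label{lem:count}
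Let $R\geq1$. Then $|B_n(R)|\geq R^n$, and every affine subspace of dimension $r$ contains at most $(21R)^r$ points of $B_n(R)$.
\end{lemma}

\begin{proof}
Since $\det L_n=1$, averaging shows that some translate of $[0,R]^n$ contains at least $R^n$ points of $L_n$. Subtracting one of these points from all of them gives at least $R^n$ lattice points in $[-R,R]^n$, and these lie in $B_n(R)$.

For the second claim, work inside the affine subspace. By (i), the $r$-dimensional balls of radius $\sqrt n/20$ about the points in question are disjoint. They all lie in an $r$-dimensional ball of radius $(R+1/20)\sqrt n$, so there are at most $(20R+1)^r$ of them.
\end{proof}

\section{The reverse Minkowski theorem and a covering consequence}\label{sec:reverse}

Minkowski's theorem says that a lattice of small determinant has many short vectors. The following converse is the main result of \cite{RSD}.

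\begin{theorem}[Regev--Stephens-Davidowitz]\label{thm:rsd}
Let $\mathcal L$ be a lattice of rank $m\geq1$, all of whose sublattices have determinant at least $1$. Then, with $t=10(\log m+2)$,
$$
        \sum_{y\in\mathcal L}e^{-\pi t^2|y|^2}\leq\frac32.
$$
\end{theorem}

We use it to cover the short vectors of an arbitrary lattice by cosets of a sublattice of small determinant. The choice of sublattice is the standard one from the theory of the canonical filtration; see \cite{RSD}.

\begin{lemma}\label{lem:cover}
Let $\mathcal M$ be a lattice of rank at most $d$, where $d\geq k_0$, and let $\tau\geq1$ and $\rho>0$. There is a sublattice $M\leq\mathcal M$ with $\det M\leq\tau^d$ such that the vectors of $\mathcal M$ of length at most $\rho$ lie in at most
$$
        \frac32\exp\left(\frac{400\pi\rho^2(\log d)^2}{\tau^2}\right)
$$
cosets of $M$.
\end{lemma}

\begin{proof}
Choose a sublattice $M$ that minimizes $\tau^{-\rank M}\det M$. The zero lattice gives the value $1$, and only finitely many sublattices have determinant at most $\tau^d$. Hence the minimum is attained, and $\det M\leq\tau^d$.

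Let $W$ be the span of $M$. By minimality, $M=\mathcal M\cap W$. Let $\mathcal N$ be the orthogonal projection of $\mathcal M$ onto $W^\perp$, so that the points of $\mathcal N$ correspond to the cosets of $M$. We may assume that $\mathcal N\neq\{0\}$. Each sublattice $N\leq\mathcal N$ is the projection of a lattice $M'$ with $M\leq M'\leq\mathcal M$. By \eqref{eq:det} and minimality,
$$
        \det N=\frac{\det M'}{\det M}\geq\tau^{\rank N}.
$$
Thus Theorem~\ref{thm:rsd} applies to $\tau^{-1}\mathcal N$, with $t\leq20\log d$. It shows that $\mathcal N$ has at most $\frac32\exp(\pi t^2\rho^2/\tau^2)$ points of length at most $\rho$. Since orthogonal projection does not increase lengths, the lemma follows.
\end{proof}

The next lemma removes the dependence on the number of generators of a cube. It is the step at which we use the integer coordinates of $\Z^d$.

\begin{lemma}\label{lem:section}
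Let $L\subset\R^n$ be a lattice, let $\lambda>0$, and let $M\leq\Z^d\oplus\lambda L$ be contained in the graph of a linear map $\R^d\to\R^n$. Suppose that the projection of $M$ to $\R^n$ spans a subspace of dimension $r_0$. Then for each $1\leq r\leq r_0$ there is a graph lattice of rank $r$ over $\lambda L$ with determinant at most $\det M$.
\end{lemma}

\begin{proof}
Let $W$ be the span of $M$ and let $m=\dim W$. Let $W_0\leq W$ be the kernel of the projection to $\R^n$, so that $\dim W_0=m-r_0$. Since $W$ lies in a graph, the coordinate functionals $z_1,\ldots,z_d$ of $\R^d$ span the dual of $W$.

Choose a set $J_0$ of $m-r_0$ indices whose coordinates form a basis of the dual of $W_0$. These coordinates are also independent on $W$. We may therefore extend $J_0$ to a set $J_1$ of $m$ indices whose coordinates form a basis of the dual of $W$. Choose $J_0\subseteq J\subseteq J_1$ with $|J|=m-r$, and put
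$$
        I=J_1\setminus J,\qquad W'=\{w\in W:z_j(w)=0\text{ for all }j\in J\}.
$$
Then $\dim W'=r$. The projection of $W'$ to $\R^I$ is injective by the choice of $J_1$. Its projection to $\R^n$ is injective because $W'\cap W_0=\{0\}$.

The coordinate projection $p_J$ maps $M$ onto a subgroup of $\Z^J$ of rank $m-r$. Its kernel $M'=M\cap W'$ therefore has rank $r$ and spans $W'$. Let $\pi$ be the orthogonal projection onto $(W')^\perp$. Since $p_J$ vanishes on $W'$, we have $p_J\circ\pi=p_J$. Moreover, $p_J$ has norm at most $1$ and is injective on $\pi(W)$. Hence
$$
        \det\pi(M)\geq\det p_J(M)\geq1,
$$
and \eqref{eq:det} gives $\det M'\leq\det M$.

Finally, project $M'$ orthogonally to $\R^I\oplus\R^n$. The image is a graph lattice of rank $r$ over $\lambda L$, and its determinant is at most $\det M'$.
\end{proof}

\section{Proof of Theorem~\ref{thm:reduced}}\label{sec:reduced}

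We now compare the upper bound for determinants from Section~\ref{sec:reverse} with the lower bound from Section~\ref{sec:random}.

\begin{proof}[Proof of Theorem~\ref{thm:reduced}]
Part (a) is contained in Lemma~\ref{lem:count}. For (b), put
$$
        S=B_n(R)\cap\phi(\{0,1\}^d),
$$
and assume that $S$ is nonempty. If $d>n^2$, then (a) gives $\log|S|\leq\sqrt d\,\log(21R)$, which is enough. We therefore suppose that $k_0\leq d\leq n^2$, and set
$$
        k=\min(d,n),\qquad\lambda=\sqrt{k/n},\qquad\tau=(\log d)^2.
$$
Note that $k_0\leq k\leq n$ and $k\geq\sqrt d$.

For each $x\in S$, choose $z(x)\in\{0,1\}^d$ with $\phi(z(x))=x$. Fix $x_0\in S$ and define
$$
        w(x)=\bigl(z(x)-z(x_0),\ \lambda(x-x_0)\bigr)\in\Z^d\oplus\lambda L_n.
$$
These vectors lie in the graph of $\lambda$ times the linear part of $\phi$. They therefore generate a lattice $\mathcal M$ of rank at most $d$. Their lengths satisfy
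$$
        |w(x)|^2\leq d+4R^2k\leq5R^2d.
$$
By Lemma~\ref{lem:cover}, there is a sublattice $M\leq\mathcal M$ with $\det M\leq\tau^d$ such that the vectors $w(x)$ lie in at most
\begin{equation}\label{eq:cosets}
        \frac32\exp\left(\frac{2000\pi R^2d}{(\log d)^2}\right)
\end{equation}
cosets of $M$.

Let $r_0$ be the dimension of the span of the projection of $M$ to $\R^n$. We claim that
\begin{equation}\label{eq:rank}
        r_0\leq64\Psi(d).
\end{equation}
We may assume that $r_0\geq1$. Put $r=\min(r_0,n-1)$, so that $r\geq r_0/2$. Lemma~\ref{lem:section} gives a graph lattice of rank $r$ over $\lambda L_n$ with determinant at most $\tau^d$. By Proposition~\ref{prop:generic}(ii), $k^{r/8}<\tau^d$. Thus
$$
        r<\frac{8d\log\tau}{\log k}\leq\frac{16\,d\log\log d}{\frac12\log d}=32\Psi(d),
$$
which proves \eqref{eq:rank}.

The points $x\in S$ for which $w(x)$ lies in a given coset of $M$ belong to an affine subspace of dimension $r_0$. By Lemma~\ref{lem:count}, there are at most $(21R)^{r_0}$ of them. Together with \eqref{eq:cosets} and \eqref{eq:rank}, this gives
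$$
        \log|S|\leq\log\frac32+\frac{2000\pi R^2d}{(\log d)^2}+64\log(21R)\,\Psi(d)\leq C_R\Psi(d),
$$
as required.
\end{proof}

To see that the bound is nearly optimal, fix $R\geq2$. Banaszczyk's transference theorem \cite{Ban} says that if the shortest nonzero vector of a full-rank lattice in $\R^n$ has length $\ell$, then the dual lattice contains $n$ independent vectors of length at most $n/\ell$. By Proposition~\ref{prop:generic}(i), the dual of $L_n$ therefore contains independent vectors $y_1,\ldots,y_n$ of length at most $10\sqrt n$. For $x\in B_n(R)$, each $\langle x,y_i\rangle$ is an integer of modulus at most $10Rn$. So $B_n(R)$ lies in a progression in $\R^n$ of volume at most $(21Rn)^n$, and hence in a $d$-cube with $d=O_R(n\log n)$. Since $|B_n(R)|\geq2^n$, the function $\Psi(d)$ cannot be replaced by $o(d/\log d)$.

\section{Passage from lattices to groups of unbounded torsion}\label{sec:transfer}

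It remains to place the balls $B_n(R)$ inside $\Gamma$. The hypothesis on the torsion enters only through the following lemma.

\begin{lemma}\label{lem:embed}
Suppose that $\Gamma$ does not have bounded torsion. For any finite sets $Z\subset\Z^m\setminus\{0\}$ and $F\subset\Gamma$, there is a homomorphism $\iota:\Z^m\to\Gamma$ with $\iota(Z)\cap F=\emptyset$.
\end{lemma}

\begin{proof}
Choose a homomorphism $\ell:\Z^m\to\Z$ that vanishes nowhere on $Z$, and put $h=\prod_{z\in Z}|\ell(z)|$. The subgroup $\{h\gamma:\gamma\in\Gamma\}$ is infinite, since otherwise $\Gamma$ would have bounded torsion. We can therefore choose $\gamma$ so that $h\gamma$ differs from each of the finitely many elements $(h/\ell(z))f$ with $z\in Z$ and $f\in F$. Then $\iota(z)=\ell(z)\gamma$ has the required property.
\end{proof}

\begin{proposition}\label{prop:transfer}
Suppose that $\Gamma$ does not have bounded torsion, and let $R\geq1$. For all large $n$ there are homomorphisms $\iota_n:L_n\oplus\Z\to\Gamma$, injective on $B_n(R)\times\{1\}$, such that the set
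$$
        \Lambda=\bigcup_n\Lambda_n,\qquad\Lambda_n=\iota_n\bigl(B_n(R)\times\{1\}\bigr),
$$
satisfies \eqref{eq:main} with a constant depending only on $R$.
\end{proposition}

\begin{proof}
Call $\sum|c_i|$ the \emph{weight} of an integer combination $\sum c_iy_i$, and put $H_n=(n^2+2)!$. We choose the $\iota_n$ in increasing order of $n$. Let $Z_n$ be the set of nonzero vectors that are combinations of weight at most $H_n$ of elements of $B_n(R)\times\{1\}$. Let $F_n\subset\Gamma$ be the set of all combinations of weight at most $H_n$ of elements of $\bigcup_{n'<n}\Lambda_{n'}$, including $0$. By Lemma~\ref{lem:embed}, we can arrange that
\begin{equation}\label{eq:generic}
        \iota_n(Z_n)\cap F_n=\emptyset.
\end{equation}
In particular, $\iota_n$ is injective on $B_n(R)\times\{1\}$ and the sets $\Lambda_n$ are disjoint. For $\gamma\in\Lambda_n$, let $\tilde x(\gamma)\in B_n(R)\times\{1\}$ be its preimage. We regard it as a vector in the $n$-th summand of $\bigoplus_n\R^{n+1}$.

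Let $Q\subseteq\Gamma$ be a $d$-cube with $d\geq k_0$. Then $Q$ is the image of $\{0,1\}^d\times\{1\}$ under a homomorphism $\Z^{d+1}\to\Gamma$. Put
$$
        S=Q\cap\bigcup_{n\geq\sqrt d}\Lambda_n,
$$
and choose a preimage $\tilde z(\gamma)\in\{0,1\}^d\times\{1\}$ of each $\gamma\in S$.

We claim that every real linear relation among the vectors $\tilde z(\gamma)$ also holds among the vectors $\tilde x(\gamma)$. The relations of minimal support span all relations, so it suffices to treat one of these. It has at most $d+2$ terms. By Cramer's rule, it can be scaled so that its coefficients $c_\gamma$ are integers of modulus at most $(d+1)!$. Its weight is then at most $(d+2)!$, and this is at most $H_n$ for every $n\geq\sqrt d$.

Applying the homomorphism $\Z^{d+1}\to\Gamma$ gives $\sum c_\gamma\gamma=0$. In other words,
$$
        \sum_n\iota_n(y_n)=0,\qquad\text{where}\quad y_n=\sum_{\gamma\in S\cap\Lambda_n}c_\gamma\tilde x(\gamma).
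$$
If some $y_n$ is nonzero, take the largest such $n$. Then $y_n\in Z_n$ and $\iota_n(y_n)\in F_n$, contrary to \eqref{eq:generic}. This proves the claim.

Consequently there is a linear map $\Phi:\R^{d+1}\to\bigoplus_n\R^{n+1}$ with $\Phi(\tilde z(\gamma))=\tilde x(\gamma)$ for all $\gamma\in S$. The vectors $\tilde x(\gamma)$ are nonzero and $\Phi$ has rank at most $d+1$, so $S$ meets at most $d+1$ of the sets $\Lambda_n$. For each such $n$, compose $z\mapsto\Phi(z,1)$ with the projection to $\R^n$ in the $n$-th summand. This gives an affine map $\phi$ such that the subset of $B_n(R)$ corresponding to $S\cap\Lambda_n$ lies in $\phi(\{0,1\}^d)$. Theorem~\ref{thm:reduced} now yields
$$
        |\Lambda\cap Q|\leq(d+1)e^{C_R\Psi(d)}+\sum_{n<\sqrt d}(21R)^n\leq e^{C_R'\Psi(d)}.
$$

A progression of volume at most $V$ lies in a $d$-cube with $d=\max(k_0,\lceil2\log_2V\rceil)$. For $V\geq100$ we have $\Psi(d)=O(\log V\cdot\log\log\log V/\log\log V)$, and \eqref{eq:main} follows.
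\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose an integer $m\geq4/p$, and let $\Lambda$ be the set given by Proposition~\ref{prop:transfer} with $R=100m$. It satisfies \eqref{eq:main}, so we need only show that it is not a $\Lambda(4/m)$ set.

Put $A_n=\iota_n(B_n(100)\times\{0\})$ and $\gamma_n=\iota_n(0,1)$. The map $\iota_n$ is injective on $B_n(100)\times\{1\}$, and hence on $B_n(100)\times\{0\}$. Theorem~\ref{thm:reduced}(a) gives
$$
        |A_n|\geq100^n,\qquad|A_n+A_n|\leq|B_n(200)|\leq4200^n.
$$
The Fourier coefficients of $D_{A_n}^2$ are supported on $A_n+A_n$ and sum to $|A_n|^2$. By Parseval's identity and the Cauchy--Schwarz inequality,
$$
        \frac{\|D_{A_n}\|_4^4}{\|D_{A_n}\|_2^4}\geq\frac{|A_n|^2}{|A_n+A_n|}\geq2^n.
$$
The polynomial $f_n=\gamma_nD_{A_n}^m$ has its frequencies in $\gamma_n+mA_n\subseteq\Lambda_n$, and
$$
        \frac{\|f_n\|_{4/m}}{\|f_n\|_{2/m}}
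        =\left(\frac{\|D_{A_n}\|_4}{\|D_{A_n}\|_2}\right)^m\geq2^{mn/4}.
$$
This ratio is unbounded, so $\Lambda$ is not a $\Lambda(4/m)$ set. Since $p\geq4/m$, it is not a $\Lambda(p)$ set either.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
Apply Proposition~\ref{prop:transfer} with $R=42^{1/\varepsilon}$, and take $A=\Lambda_n$. Then $|A|\geq R^n$ and
$$
        |A+A|\leq|B_n(2R)|\leq(42R)^n=R^{(1+\varepsilon)n}\leq|A|^{1+\varepsilon}.
$$
The bound \eqref{eq:main} holds for $A$ because $A\subseteq\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:freiman}]
Suppose that every element of $\Gamma$ has order dividing $N$. The main theorem of \cite{GGMT} says that a finite nonempty set $A$ with $|A+A|\leq K|A|$ is covered by $(2K)^{O(N^3)}$ cosets of a subgroup of size at most $|A|$. A coset of a finite subgroup is a proper progression, so the coset containing the most points of $A$ will serve as $P$.

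Conversely, suppose that $\Gamma$ does not have bounded torsion and that some $C\geq1$ has the stated property. Take $A$ from Theorem~\ref{thm:doubling} with $\varepsilon=1/(2C)$, and let $K=|A|^\varepsilon$. We obtain a progression of volume at most $(2|A|^2)^C$ that contains at least $2^{-C}|A|^{1/2}$ points of $A$. By \eqref{eq:main} it contains only $|A|^{o(1)}$ points of $A$, which is a contradiction when $A$ is large.
\end{proof}

We finish with the classical argument for the necessary condition.

\begin{proof}[Proof of Theorem~\ref{thm:rudin}]
Let $k=\lceil p\rceil$, and let $0P=\{0\}$. The ratios $|(j+1)P|/|jP|$ for $0\leq j<k$ have product $|kP|$. So for one of the sets $B=jP$ we have $|B+P|\leq|kP|^{1/k}|B|$. The polynomial $u=|B|^{-1}D_{B+P}\overline{D_B}$ satisfies $\widehat u=1$ on $P$, and
$$
        \|u\|_1^2\leq\frac{|B+P|}{|B|}\leq|kP|^{1/k},\qquad
        \|u\|_2^2\leq|B+P|\leq|kP|.
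$$
Let $p'$ be the exponent conjugate to $p$. The dual form of the $\Lambda(p)$ inequality, followed by H\"older's inequality, gives
$$
        |\Lambda\cap P|\leq\sum_{\gamma\in\Lambda}|\widehat u(\gamma)|^2
        \leq C\|u\|_{p'}^2
        \leq C\|u\|_1^{2-4/p}\|u\|_2^{4/p}
        \leq C|kP|^{3/p}.
$$
The rank $s$ of $P$ is at most $\log_2\vol P$, and $k\leq2p$. Hence $|kP|\leq k^s\vol P\leq(\vol P)^{2+\log_2p}$, which completes the proof.
\end{proof}

\end{document}
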